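\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\wt}{\widetilde}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\title[Vortex motion from $N$-particle dynamics]{Motion of quantized vortices in the $N$-particle dynamics of a two-dimensional Bose gas}
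\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ bosons on the two-dimensional unit torus, with a repulsive interaction of scattering length $e^{-4\pi N\eps^2}$. Hard discs are allowed. The healing length $\eps$ may tend to zero as fast as a small power of $N$. We prove that a condensate carrying finitely many vortices stays completely condensed under the many-body Schr\"odinger evolution, and that its vortices obey the Kirchhoff--Onsager law up to their first collision.
\end{abstract}

\maketitle

\section{Introduction}

The wave function $\Psi_{N,t}\in L^2_s(\T^N)$ of $N$ bosons on the torus $\T=\R^2/\Z^2$ solves
\begin{equation}\label{eq:schr}
i\partial_t\Psi_{N,t}=H_N\Psi_{N,t},\qquad H_N=\sum_{i=1}^N-\Delta_i+\sum_{i<k}V_\fa(x_i-x_k).
\end{equation}
Here $V_\fa(x)=\fa^{-2}V(x/\fa)$, and $V\ge0$ has finite range and scattering length one. We parametrize the scattering length of $V_\fa$ by
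\begin{equation}\label{eq:scaling}
\fa=e^{-4\pi N\eps^2},\qquad g=\eps^{-2}.
\end{equation}

For fixed $\eps$ this is the two-dimensional Gross--Pitaevskii regime; see \cite{LSY,CCS} for its ground state and spectrum. Jeblick, Leopold and Pickl \cite{JLP} showed, in the plane, that Bose--Einstein condensation is preserved in time and that the condensate solves
\begin{equation}\label{eq:GP}
i\partial_t\ph=-\Delta\ph+g|\ph|^2\ph .
\end{equation}
In three dimensions the corresponding results go back to \cite{ESY,P,BS}. Approximations in norm were obtained in \cite{BNNS} below the Gross--Pitaevskii scaling and in \cite{COS} at that scaling.

The parameter $\eps$ is the healing length, which is the size of a vortex core. Vortices become well separated objects in the Thomas--Fermi limit $\eps\to0$. In this limit \eqref{eq:GP} has two time scales. Sound crosses the torus in a time of order $\eps$, and on this scale smooth flows follow the compressible Euler equations. Vortices move only in times of order one. That they follow the Kirchhoff--Onsager system of point vortices was proved by Colliander and Jerrard \cite{CJ} and by Lin and Xin \cite{LX}. Quantitative estimates are given in \cite{JS2}, and nonzero momentum on the torus is treated in \cite{ZBJ}.

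It is natural to ask whether this law follows from \eqref{eq:schr} when $N\to\infty$ and $\eps\to0$ together. The error bounds in derivations of \eqref{eq:GP} grow at least exponentially in $gt$. Passing through \eqref{eq:GP} therefore allows at most logarithmic growth of $g$ with $N$. For instance, Dimonte and Giacomelli \cite{DG} study the Thomas--Fermi regime for a softer interaction in three dimensions, and they reach the time scale of vortex motion when the coupling satisfies $g^3\ll\ln\ln N$.

Joint limits leading to smooth fluid equations are better understood. The compressible Euler equations were derived on the acoustic time scale in \cite{CSWZ,CSZ,ChSZ}. A polynomial relation between $\eps$ and $N$ is reached in \cite{CSZ} below the Gross--Pitaevskii scaling, and is stated as an open problem at that scaling in \cite{ChSZ}. For Coulomb interactions, smooth incompressible flows were obtained in \cite{R}. None of these works covers the motion of individual vortices.

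In this paper we derive the Kirchhoff--Onsager law from \eqref{eq:schr} for all $N^{-\sigma}\le\eps\ll1$, with an absolute constant $\sigma>0$. To our knowledge this is the first such derivation in which $g$ may be a power of $N$.

We use two ideas. The first, in the spirit of Brennecke, Nam, Napi\'orkowski and Schlein \cite{BNNS}, is to remove the short-range correlations with a map constructed from the two-body scattering problem, and then to control the overlap of two evolutions by energy bounds. The second is localization, which was also used in \cite{NN}. An estimate valid on only part of the Hilbert space can be applied after inserting a cutoff in a collective variable, if the cutoff almost commutes with the generator. In \cite{BNNS} this variable is the number of excitations. Here we localize in the degrees and positions of the vortices, and we let the cutoff move with them. This avoids any linearization of \eqref{eq:GP}, and with it the factor $e^{Cgt}$.

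To state the result we need some notation. Let $x^\perp=(-x_2,x_1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$. For $u\in H^1(\T)$ put
\[
j(u)=\Im(\bar u\nabla u),\qquad \omega(u)=\curl j(u),\qquad
E_\eps(u)=\int_\T\frac12|\nabla u|^2+\frac{(1-|u|^2)^2}{4\eps^2}.
\]
We write $E_\eps(u;A)$ for the integral over a set $A$. Let $I(K)$ be the minimum of $E_1(u;B_K)$ over functions with $u=x/|x|$ on $\partial B_K$. The limit $c_*=\lim_{K\to\infty}(I(K)-\pi\ln K)$ exists \cite{BBH}.

Let $\Gamma$ be the even periodic solution of $\Delta\Gamma=2\pi(\delta_0-1)$ with $\Gamma(x)=\ln|x|+O(|x|^2)$ near zero. Fix degrees $d_1,\dots,d_n\in\{\pm1\}$ with sum zero. For $z\in(\R^2)^n$ with components distinct modulo $\Z^2$, set
\[
q_z=-2\pi\sum_kd_kz_k^\perp,\qquad j_z=q_z+\sum_kd_k\nabla^\perp\Gamma(\cdot-z_k).
\]
With this choice of $q_z$ all circulations of $j_z$ lie in $2\pi\Z$. Hence there is a function $u_z$ of modulus one with $j(u_z)=j_z$, unique up to a constant phase. Its renormalized energy is
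\begin{equation}\label{eq:W}
\begin{split}
W(z)&=\lim_{s\to0}\Big[\frac12\int_{\T\setminus\bigcup_kB_s(z_k)}|j_z|^2-n\pi\ln\frac1s\Big]\\
&=\frac12|q_z|^2-\pi\sum_{k\ne l}d_kd_l\Gamma(z_k-z_l).
\end{split}
\end{equation}
The Kirchhoff--Onsager system is
\begin{equation}\label{eq:K}
\dot z_k=2K_k(z),\qquad K_k(z)=q_z+\sum_{l\ne k}d_l\nabla^\perp\Gamma(z_k-z_l).
\end{equation}
It can be written as $\pi d_k\dot z_k=-(\nabla_{z_k}W)^\perp$, so it conserves $W$.

\medskip
{\it Hypothesis A:} The potential $V\ge0$ is radial and vanishes for $|x|>R_0$. It is infinite for $|x|<r_0$ and bounded elsewhere, where $r_0\ge0$. Its scattering length is one. The sequence $\eps=\eps_N$ tends to zero and satisfies $\eps\ge N^{-\sigma}$. The solution $z(t)$ of \eqref{eq:K} with $z(0)=z^0$ has no collision in $[0,T]$.

\medskip
{\it Remark:} If $r_0>0$, then $H_N$ carries Dirichlet conditions on the boundary of the allowed region, and wave functions are extended by zero. Scattering length one means that the radial solution $f_V\ge0$ of $-2\Delta f_V+Vf_V=0$, vanishing on the core, can be normalized to equal $\ln|x|$ for $|x|\ge R_0$. Since $|x|f_V'$ is nondecreasing, $0\le f_V'\le1/|x|$.

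\medskip
Put $L=|\ln\eps|$ and $E_N=n\pi L+nc_*+W(z^0)$. As in \cite{CJ}, we call normalized functions $\ph_N\in H^1(\T)$ \emph{well prepared} if
\begin{equation}\label{eq:wp}
j(\ph_N)\to j_{z^0}\ \text{ in distributions},\qquad E_\eps(\ph_N)\le E_N+o(1).
\end{equation}
We denote by $\gamma_{N,t}$ the one-particle reduced density of $\Psi_{N,t}$, with trace one. The current is $J_{N,t}(x_1)=\Im\int\overline{\Psi_{N,t}}\,\nabla_1\Psi_{N,t}\,dx_2\cdots dx_N$.

\begin{theorem}\label{thm:main}
There is an absolute constant $\sigma>0$ such that the following holds under Hypothesis A. Let $\ph_N$ be well prepared, and let $\Psi_{N,0}$ be normalized with
\begin{equation}\label{eq:ass}
1-\langle\ph_N,\gamma_{N,0}\ph_N\rangle=o(L^{-2}),\qquad
\frac1N\langle\Psi_{N,0},H_N\Psi_{N,0}\rangle\le\frac g2+2E_N+o(1).
\end{equation}
Then, as $N\to\infty$,
\begin{equation}\label{eq:res1}
\sup_{t\in[0,T]}\tr\Big|\gamma_{N,t}-|u_{z(t)}\rangle\langle u_{z(t)}|\Big|\to0,
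\end{equation}
and for every $\chi\in C^\infty(\T)$,
\begin{equation}\label{eq:res2}
\sup_{t\in[0,T]}\Big|\int\chi\,\curl J_{N,t}-2\pi\sum_kd_k\chi(z_k(t))\Big|\to0.
\end{equation}
\end{theorem}

The second theorem shows that every vortex configuration can be realized.

\begin{theorem}\label{thm:data}
Under Hypothesis A there exist $\ph_N$ and $\Psi_{N,0}$ satisfying \eqref{eq:wp} and \eqref{eq:ass}.
\end{theorem}

{\it Remarks:}
\begin{itemize}
\item[1)] The assumptions \eqref{eq:ass} involve only the condensate fraction and the mean energy. No special form of the initial state is required. The quantity $g/2+2E_\eps(\ph)$ is the Gross--Pitaevskii energy of a normalized $\ph$.
\item[2)] The interval $[0,T]$ contains of order $\eps^{-2}$ healing times. This number can be a power of $N$.
\item[3)] The exponent $\sigma$ given by the proof is small, and we have not optimized it. We obtain no rate in \eqref{eq:res1} and \eqref{eq:res2}, because the Ginzburg--Landau estimates are used in qualitative form. Collisions and three-dimensional vortex filaments are not covered.
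\end{itemize}

\section{Outline of the proof}

Throughout, $N$ is large, and $C$ may depend on $V$, $T$ and $z(\cdot)$. We fix the scales
\[
\ell=N^{-20},\qquad \Lambda_0=g^4,\qquad \Lambda=g^{200},\qquad \kappa=g\Lambda^{-1/4}=g^{-49}.
\]
A quantity is called \emph{negligible} if it is bounded by $C\Lambda^{c_1}N^{-c_2}$ with absolute constants $c_1,c_2>0$. Only finitely many such exponents occur. We choose $\sigma$ so small that all negligible quantities are $O(g^{-100})$.

\subsection{Removing the correlations}
We first replace $V_\fa$ by a weak potential with the same scattering length. Let $m\in C_c^\infty(B_1)$ be radial and nonnegative with integral one. Put $m_\ell=\ell^{-2}m(\cdot/\ell)$ and $\lambda_\ell=m_\ell*\ln|\cdot|$. Then $\lambda_\ell\ge\ln|x|$, with equality for $|x|\ge\ell$. Choose a smooth radial cutoff $0\le\vartheta_0\le1$, equal to one on $B_{1/8}$ and supported in $B_{1/4}$. Define on $\T$
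\[
f=1+\frac g{4\pi N}\vartheta_0\lambda_\ell,\qquad w=\frac{m_\ell}f,\qquad
\wt H_N=\sum_i-\Delta_i+\frac gN\sum_{i<k}w(x_i-x_k).
\]
Then $-2\Delta f+(g/N)wf=0$ on $B_{1/8}$. Moreover
\begin{equation}\label{eq:f}
|f-1|\le\frac{Cg\ln N}N,\qquad |\nabla^kf(x)|\le\frac{Cg}{N(|x|+\ell)^k}\quad(k=1,2).
\end{equation}

\begin{lemma}\label{lem:comp}
Let $\Psi\in L^2_s(\T^N)$ be normalized with $\langle\Psi,H_N\Psi\rangle\le Ng$. Then, for all $t\in\R$,
\[
\|e^{-itH_N}\Psi-e^{-it\wt H_N}\Psi\|\le C(1+|t|)\,gN^{-1/8}.
\]
\end{lemma}

On $L^2_s(\T^N)$ we set
\[
\cH=\frac{\wt H_N}{2N}-\frac g4,\qquad \Pi_\lambda=\one(\cH\le\lambda).
\]
The operator $\cH$ is the quantum counterpart of $E_\eps$.

\subsection{The condensate as a random field}
Let $P$ project onto the momenta $p\in2\pi\Z^2$ with $|p|\le\Lambda$. Put $\fh=PL^2(\T)$ and $D=\dim\fh\le C\Lambda^2$. Let $a_p$ be the annihilation operators on the bosonic Fock space $\cF$ over $L^2(\T)$. Let $\tilde a_p$, $|p|\le\Lambda$, be those on an auxiliary Fock space $\cF(\fh)$ with vacuum $\Omega$. On $\cF\otimes\cF(\fh)$ the operators
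\[
u_p=N^{-1/2}(a_p+\tilde a_p^*),\qquad |p|\le\Lambda,
\]
are normal and commute with each other. We regard $u(x)=\sum_pu_pe^{ip\cdot x}$ as a random element of $\fh$. For a normalized $\Phi\in L^2_s(\T^N)$, we denote by $\bP_\Phi$ its law in the state $\wt\Phi=\Phi\otimes\Omega$, and by $\E_\Phi$ the expectation. For every event $A$,
\begin{equation}\label{eq:TV}
|\bP_\Phi(A)^{1/2}-\bP_\Psi(A)^{1/2}|\le\|\Phi-\Psi\|.
\end{equation}

The law $\bP_\Phi$ is the Husimi measure of the low modes, and the doubling of modes goes back to \cite{AK}. A classical treatment of finitely many modes was used for rotating gases in \cite{LS}. Liouville equations for limits of such measures appear in \cite{AN}.

\begin{lemma}\label{lem:mom}
Let $\Phi$ be normalized with $\|\nabla_1\Phi\|^2\le g$. Let $\gamma$ and $J$ be its reduced density and current. Then
\[
\tr\big|\gamma-\E_\Phi|u\rangle\langle u|\big|\le C\kappa,\qquad
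\E_\Phi(\|u\|^2-1)^2\le C\kappa^2,\qquad \E_\Phi\|\nabla u\|^2\le2g.
\]
For smooth divergence-free $X$ we also have $|\int X\cdot J-\E_\Phi\int X\cdot j(u)|\le C_X\kappa$.
\end{lemma}

For a smooth real function $G$ on $\fh$, let $G'(u)\in\fh$ be the function with Fourier coefficients $\partial G/\partial\bar u_p$. The derivative of $G$ in the direction of the flow \eqref{eq:GP} is
\[
\cL G(u)=2\Im\langle G'(u),-\Delta u+g|u|^2u\rangle .
\]
We call $G$ \emph{admissible} if $0\le G\le1$ and its first and second derivatives, with respect to the $L^2$ norm, are bounded by $\Lambda^{10}$.

\begin{lemma}\label{lem:liou}
We have $\cH\ge-1$. Let $\lambda\le g/4$ and let $\Phi\in\Ran\Pi_\lambda$ be normalized. Then
\begin{equation}\label{eq:tail}
\bP_\Phi\big(E_\eps(u)\ge\lambda+1/g\big)\le Cg^{-47},\qquad \E_\Phi\|u\|_4^4\le C.
\end{equation}
If $\Phi_t=e^{-it\wt H_N}\Phi$ and $G$ is admissible, then
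\begin{equation}\label{eq:liou}
\Big|\frac d{dt}\E_{\Phi_t}G-\E_{\Phi_t}\cL G\Big|\le Cg\kappa\Big(1+\sup_u\|G'(u)\|_{L^\infty}\Big).
\end{equation}
\end{lemma}

It matters that \eqref{eq:tail} is a bound in probability. A bound on the mean of $E_\eps(u)$ would allow a small probability of losing vortices to pay for sound waves in the other configurations.

\subsection{Vortex observables}
Fix $\rho\in(0,1/10)$ such that the points $z_k(t)$ are at distance at least $10\rho$ on $\T$ for all $t\in[0,T]$. Let $0\le\vartheta\le1$ be smooth, equal to one on $B_\rho$ and supported in $B_{2\rho}$. Write $\vartheta_k=\vartheta(\cdot-z_k(t))$.

The first observables measure the degrees and the circulations around the torus. For $k\le n$ and $\alpha\in\{1,2\}$ put
\begin{gather*}
\nu_k=\frac{d_k}{2\pi}\int\vartheta_k\,\omega(v)-1,\qquad
\mu_\alpha=\int Z_\alpha\cdot j(v)-(q_{z})_\alpha,\\
Z_\alpha=e_\alpha-\nabla^\perp\sum_k\vartheta_k\,\big((x-z_k)^\perp\big)_\alpha .
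\end{gather*}
The field $Z_\alpha$ is divergence free, has mean $e_\alpha$, and vanishes on every $B_\rho(z_k)$. We collect these numbers in the vector $\tau(t,v)=(\nu,\mu)$.

The remaining observables measure the displacements. Let
\[
X_{k\alpha}=-\frac{d_k}{2\pi}\nabla^\perp\big[\vartheta_k\,(x-z_k)_\alpha\big].
\]
Its gradient is supported in the annulus $\rho\le|x-z_k|\le2\rho$. Let $\zeta^0_{k\alpha}$ be the mean-zero solution of
\begin{equation}\label{eq:zeta}
\operatorname{div}\big[\nabla\zeta^0_{k\alpha}+(\nabla X_{k\alpha}+\nabla X_{k\alpha}^T)j_{z}\big]=0.
\end{equation}
It is smooth in $(t,x)$. For a parameter $r\in(0,\rho]$ we flatten it near the vortices:
\[
\zeta_{k\alpha}=\zeta^0_{k\alpha}-\sum_l\vartheta\big(\rho(x-z_l)/r\big)\big(\zeta^0_{k\alpha}-\zeta^0_{k\alpha}(z_l)\big).
\]
Then $\zeta_{k\alpha}$ is constant on each $B_r(z_l)$, and $\|\nabla\zeta_{k\alpha}-\nabla\zeta^0_{k\alpha}\|_2\le Cr$. We define $\eta(t,v)\in\R^{2n}$ by
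\[
\eta_{k\alpha}=\int X_{k\alpha}\cdot j(v)+\int\zeta_{k\alpha}(|v|^2-1).
\]
The second term is small. Its derivative cancels the linear effect of sound waves, which in \cite{CJ} is removed by averaging in time.

Up to a constant, $\eta_{k\alpha}=\langle v,Bv\rangle$ with $B=-iX_{k\alpha}\cdot\nabla+\zeta_{k\alpha}$. Since $X_{k\alpha}$ is divergence free, $\Im\langle Bv,|v|^2v\rangle=0$. The derivative of $\eta_{k\alpha}$ along \eqref{eq:GP} is therefore $\partial_t\eta_{k\alpha}+2\Im\langle Bv,-\Delta v\rangle$, that is,
\begin{equation}\label{eq:etadot}
\dot\eta_{k\alpha}(t,v):=\partial_t\eta_{k\alpha}+2\int\nabla X_{k\alpha}:\Re(\nabla\bar v\otimes\nabla v)+2\int\nabla\zeta_{k\alpha}\cdot j(v).
\end{equation}

\begin{lemma}\label{lem:vortex}
There is $C_0>0$, independent of $r$, with the following property. Let $t_N\to t$ in $[0,T]$ and write $z=z(t)$. Let $v_N\in H^1(\T)$ satisfy
\[
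\limsup\,(E_\eps(v_N)-E_N)\le0,\qquad |\tau(t_N,v_N)|\le\tfrac12,\qquad |\eta(t_N,v_N)|\le\tfrac r4.
\]
Then there are a configuration $b$ with $|b-z|\le r/2$ and a real $\theta\in H^1(\T)$ such that, along a subsequence:
\begin{itemize}
\item[(i)] $\omega(v_N)\to2\pi\sum_kd_k\delta_{b_k}$ in distributions, $v_N\to e^{i\theta}u_b$ in $L^2$, $\tau(t_N,v_N)\to0$ and $\eta(t_N,v_N)\to b-z$;
\item[(ii)] $\frac12\|\nabla\theta\|^2\le\lim(E_\eps(v_N)-E_N)+W(z)-W(b)$;
\item[(iii)] $\limsup|\dot\eta(t_N,v_N)|\le C_0(|b-z|+r^2)$.
\end{itemize}
\end{lemma}

To prove Theorem \ref{thm:main} we construct a cutoff $G_t$ in the variables $\tau$ and $\eta$. By Lemma \ref{lem:vortex}, it does not decrease along \eqref{eq:GP} on fields of energy at most $E_N+o(1)$. By Lemma \ref{lem:liou}, its expectation then stays close to one.

Sections \ref{sec:comp}, \ref{sec:field} and \ref{sec:vortex} contain the proofs of the lemmas. The theorems are proved in Section \ref{sec:main}.

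\section{Comparison with the regularized dynamics}\label{sec:comp}

H\"older's inequality and the embeddings $H^1(\T)\subset L^q(\T)$, $q<\infty$, give $|x|^{-s}\le C_s(1-\Delta)$ for $0<s<2$. Taking $s=2-1/80$, we obtain
\begin{equation}\label{eq:hardy}
w(x)\le C(|x|+\ell)^{-2}\le CN^{1/4}(1-\Delta).
\end{equation}
The next estimate is a two-dimensional version of the second-order energy estimate of Erd\H os, Schlein and Yau \cite{ESY}. We follow their argument.

\begin{proposition}\label{prop:H2}
Let $\Phi$ be smooth and symmetric, and let $\phi=\Phi/f(x_1-x_2)$. Then
\[
\|(1-\Delta_1)^{1/2}(1-\Delta_2)^{1/2}\phi\|\le C\|(1+\wt H_N/N)\Phi\|.
\]
\end{proposition}

\begin{proof}
Let $U=gw/N$ and $U_{ik}=U(x_i-x_k)$. Write $\wt H_N=\sum_ih_i$ with $h_i=-\Delta_i+\frac12\sum_{k\ne i}U_{ik}$. By symmetry,
\[
\|\wt H_N\Phi\|^2\ge N(N-1)\Re\langle h_1\Phi,h_2\Phi\rangle.
\]
For $i=1,2$ put $t_i=-\Delta_i+\frac12U_{12}$. The multiplication operator $h_1-t_1$ is nonnegative and independent of $x_2$, and the same holds with $1$ and $2$ exchanged. Hence
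\[
\Re\langle t_1\Phi,t_2\Phi\rangle\le\Re\langle h_1\Phi,h_2\Phi\rangle\le 2N^{-2}\|\wt H_N\Phi\|^2.
\]
We have $t_i\Phi=f(L_i+s)\phi$, where $L_i=-f^{-2}\nabla_i\cdot f^2\nabla_i$ and $s=-\Delta f/f+U/2$. The function $s$ vanishes on $B_{1/8}$ and is bounded in $C^1$. After an integration by parts, the terms containing $s$ are bounded by $C(\|\phi\|^2+\|\nabla_1\phi\|^2)$. By \eqref{eq:f} and \eqref{eq:hardy},
\[
\|\phi\|^2+\|\nabla_1\phi\|^2\le C\langle\Phi,(1-\Delta_1)\Phi\rangle\le C\langle\Phi,(1+\wt H_N/N)\Phi\rangle .
\]
Finally, $[\nabla_1,L_2]=-2(\nabla_1\nabla_2\ln f)\nabla_2$. Therefore
\[
\Re\int f^2\,\overline{L_1\phi}\,L_2\phi\ge\int f^2|\nabla_1\nabla_2\phi|^2-\frac{Cg}N\int\frac{|\nabla_1\phi||\nabla_2\phi|}{(|x_1-x_2|+\ell)^2}.
\]
Apply \eqref{eq:hardy} to $\nabla_1\phi$ in the variable $x_2$, and to $\nabla_2\phi$ in the variable $x_1$. The last term is then at most $CgN^{-3/4}(\|\nabla_1\nabla_2\phi\|^2+\|\nabla_1\phi\|^2)$, which can be absorbed.
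\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:comp}]
We use the quotient of the two scattering solutions, a device that also appears in \cite{P,JLP}. Let
\[
F(x)=\frac{f_V(x/\fa)}{|\ln\fa|\,f(x)}\quad\text{for }|x|\le\ell,\qquad F(x)=1\quad\text{for }|x|>\ell.
\]
On $B_{1/8}$ the denominator equals $|\ln\fa|+\lambda_\ell$, and $R_0\fa\le\ell$. So $0\le F\le1$, the function $F$ is Lipschitz and vanishes on the core, and $|\nabla F(x)|\le C|x|^{-1}\one(|x|\le\ell)$. Outside the core, the two scattering equations give
\begin{equation}\label{eq:F}
-2\Delta F+(V_\fa-gw/N)F=4\nabla F\cdot\nabla f/f.
\end{equation}

Put $F_{ik}=F(x_i-x_k)$ and $\mathbf F=\prod_{i<k}F_{ik}$. Let $\Phi$ be smooth and symmetric, and let $\phi_{ik}=\Phi/f(x_i-x_k)$. Then $\mathbf F\Phi$ lies in the domain of $H_N$. By \eqref{eq:F}, the terms of $(H_N\mathbf F-\mathbf F\wt H_N)\Phi$ that involve only the pair $(i,k)$ add up to $-2f\,(\nabla F)(x_i-x_k)\cdot(\nabla_i-\nabla_k)\phi_{ik}$, multiplied by the other factors of $\mathbf F$. Hence, in the allowed region,
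\[
|(H_N\mathbf F-\mathbf F\wt H_N)\Phi|\le C\sum_{i\ne k}|\nabla F_{ik}||\nabla_i\phi_{ik}|+\sum_{i,k,l\text{ distinct}}|\nabla F_{ik}||\nabla F_{il}||\Phi|.
\]
We pair this with a symmetric $\Xi\in H^1$. Write $r_{ik}=|x_i-x_k|$ and $\|\Xi\|_*=\|(1-\Delta_1)^{1/2}\Xi\|$. The first sum contributes at most
\[
CN^2\ell^{1/2}\|r_{12}^{-3/4}\Xi\|\,\|r_{12}^{-3/4}\nabla_1\phi_{12}\|.
\]
The second sum contributes at most
\[
CN^3\big\|\one(r_{12},r_{13}\le\ell)(r_{12}r_{13})^{-1/4}\Xi\big\|\,\big\|(r_{12}r_{13})^{-3/4}\phi_{23}\big\|.
\]
For $r_{12},r_{13}\le\ell$ we have $(r_{12}r_{13})^{-1/2}\le\ell^{1/2}(r_{12}^{-3/2}+r_{13}^{-3/2})$. Using $|x|^{-3/2}\le C(1-\Delta)$ and Proposition \ref{prop:H2}, we arrive at
\begin{equation}\label{eq:inter}
|\langle\Xi,(H_N\mathbf F-\mathbf F\wt H_N)\Phi\rangle|\le CN^3\ell^{1/4}\|\Xi\|_*\|(1+\wt H_N/N)\Phi\|.
\end{equation}
Moreover, $(1-\mathbf F)^2\le\sum_{i<k}\one(r_{ik}\le\ell)$, so that $\|(1-\mathbf F)\Phi\|\le CN\ell^{3/4}\|\Phi\|_*$.

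Now let $\Psi$ be as in the lemma. By \eqref{eq:hardy}, $\langle\Psi,\wt H_N\Psi\rangle\le Cg^2N^{5/4}$. Thus $\Phi=\one(\wt H_N\le N^{3/2})\Psi$ is smooth and satisfies $\|\Psi-\Phi\|^2\le Cg^2N^{-1/4}$. Put $\Psi_t=e^{-itH_N}\Psi$ and $\Phi_t=e^{-it\wt H_N}\Phi$. Conservation of energy gives $\|\Psi_t\|_*^2\le1+g$ and $\|(1+\wt H_N/N)\Phi_t\|\le2N^{1/2}$. By \eqref{eq:inter},
\[
\Big|\frac d{dt}\langle\Psi_t,\mathbf F\Phi_t\rangle\Big|\le Cg^{1/2}N^{-3/2}.
\]
We integrate and remove $\mathbf F$ at the times $0$ and $t$. This yields
\[
\|\Psi_t-\Phi_t\|^2\le\|\Psi-\Phi\|^2+C(1+|t|)g^{1/2}N^{-3/2},
\]
and the lemma follows.
\end{proof}

\section{Analysis of the random field}\label{sec:field}

\begin{proof}[Proof of Lemma \ref{lem:mom}]
Since $\tilde a_p\Omega=0$, we have $\E_\Phi|u\rangle\langle u|=P\gamma P+N^{-1}P$. Also $\|(1-P_1)\Phi\|^2\le g\Lambda^{-2}$, where $P_1$ is $P$ acting on the first particle. These two facts give the first and third bounds. They also give the bound for the current, because $B=-iX\cdot\nabla$ satisfies
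\[
|\tr(B-PBP)\gamma|\le C_X\|(1-P_1)\Phi\|\,\|\nabla_1\Phi\|.
\]
For the second bound, let $\mathcal N_<=\sum_{|p|\le\Lambda}a_p^*a_p$. Then
\[
\|u\|^2\,\wt\Phi=N^{-1}\Big(\mathcal N_<+D+\sum_{|p|\le\Lambda}a_p^*\tilde a_p^*\Big)\wt\Phi .
\]
The last sum, applied to $\wt\Phi$, has squared norm at most $N+D$. On the $N$-particle sector, $1-\mathcal N_</N$ lies between $0$ and $1$, and its expectation is at most $g\Lambda^{-2}$. The bound follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:liou}]
Let $\Phi\in\Ran\Pi_{g/4}$ be normalized, so that $\wt H_N\le Ng$ on this subspace. Put $\psi_x=N^{-1/2}\sum_pe^{ip\cdot x}a_p$, and let $\psi_x^<$ be the part of this sum with $|p|\le\Lambda$. Below, $\iint w$ stands for $\iint dx\,dy\,w(x-y)$. The energy bound gives $\iint w\,\|\psi_y\psi_x\Phi\|^2\le2$.

\medskip\noindent{\it Step 1.} We claim that
\begin{equation}\label{eq:repl}
\int\|(\psi_x-u(x))\wt\Phi\|^2dx+\iint w\,\|(\psi_y\psi_x-u(y)u(x))\wt\Phi\|^2\le C\kappa^2.
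\end{equation}
The difference $u(x)-\psi_x^<$ is $N^{-1/2}$ times an auxiliary creation operator. Hence
\[
\|(\psi^<_x-u(x))\wt\Phi\|=(D/N)^{1/2},\qquad
\|(\psi^<_y\psi^<_x-u(y)u(x))\wt\Phi\|\le CDN^{-1/2},
\]
and both are negligible. Also $\int\|(\psi_x-\psi^<_x)\Phi\|^2dx\le g\Lambda^{-2}$. It remains to prove
\begin{equation}\label{eq:high}
\|w(x_1-x_2)^{1/2}(1-P_1P_2)\Phi\|\le C\kappa .
\end{equation}
We have $\sup_k\sum_p\langle p\rangle^{-3/2}\langle k-p\rangle^{-3/2}<\infty$. The Cauchy--Schwarz inequality in Fourier space therefore gives
\[
w(x_1-x_2)\le C(1-\Delta_1)^{3/4}(1-\Delta_2)^{3/4}.
\]
Write $\Phi=\phi+(f-1)\phi$, with $\phi$ as in Proposition \ref{prop:H2}. By that proposition, $\phi$ contributes at most $Cg\Lambda^{-1/4}$ to \eqref{eq:high}. Since $\|w^{1/2}P_1\|\le C\Lambda$, the second term contributes at most $\|f-1\|_\infty(\|w^{1/2}\phi\|+C\Lambda\|\phi\|)$, which is negligible. This proves \eqref{eq:repl}.

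\medskip\noindent{\it Step 2.} In the representation in which $u$ is diagonal,
\[
a_p=\tfrac12N^{1/2}u_p+N^{-1/2}\partial/\partial\bar u_p\qquad(|p|\le\Lambda),
\]
while the other $a_p$ commute with $u$. For admissible $G$ this gives $[\psi_x,G]=N^{-1}G'(x)$, where $G'(x)$ is the value of $G'(u)$ at $x$. Consequently,
\[
\psi_y\psi_xG=G\psi_y\psi_x+N^{-1}\big(G'(x)\psi_y+G'(y)\psi_x\big)+N^{-2}G''(x,y),
\]
with $|G''(x,y)|\le CD\Lambda^{10}$. We insert this in the second quantized form of $\wt H_N$ and obtain
\begin{equation}\label{eq:exp}
N^{-1}\langle G\wt\Phi,\wt H_N\wt\Phi\rangle=I_0+N^{-1}I_1+N^{-2}I_2,
\end{equation}
where
\begin{align*}
I_0&=\frac1N\sum_p|p|^2\langle a_p\wt\Phi,Ga_p\wt\Phi\rangle+\frac g2\iint w\,\langle\psi_y\psi_x\wt\Phi,G\psi_y\psi_x\wt\Phi\rangle,\\
I_1&=\sum_{|p|\le\Lambda}|p|^2\Big\langle\frac{\partial G}{\partial\bar u_p}\wt\Phi,N^{-1/2}a_p\wt\Phi\Big\rangle+g\iint w\,\langle G'(x)\psi_y\wt\Phi,\psi_y\psi_x\wt\Phi\rangle.
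\end{align*}
The term $I_0$ is real, and $|I_1|+|I_2|\le C\Lambda^{20}$.

In $I_0$ we drop the nonnegative kinetic terms with $|p|>\Lambda$. In the remaining kinetic terms of $I_0$ and $I_1$ we replace $N^{-1/2}a_p$ by $u_p$, at a negligible cost. In the interaction terms we use \eqref{eq:repl}. Finally we replace $w$ by the Dirac measure. This last error is negligible, because $w=m_\ell/f$, $\|\nabla u\|_\infty\le C\Lambda^2\|u\|$ and $\E_\Phi\|u\|^4\le C$. The result is
\begin{align}
I_0&\ge\E_\Phi\Big[G\Big(\|\nabla u\|^2+\frac g2\|u\|_4^4\Big)\Big]-Cg\kappa,\label{eq:I0}\\
|I_1-\E_\Phi\langle G'(u),-\Delta u+g|u|^2u\rangle|&\le Cg\kappa\Big(1+\sup_u\|G'(u)\|_{L^\infty}\Big).\label{eq:I1}
\end{align}
Since $\frac d{dt}\E_{\Phi_t}G=2\Im\langle G\wt\Phi_t,\wt H_N\wt\Phi_t\rangle$, the bound \eqref{eq:liou} follows from \eqref{eq:exp} and \eqref{eq:I1}.

\medskip\noindent{\it Step 3.} We take the real part of \eqref{eq:exp}. With \eqref{eq:I0} and $\E_\Phi|\|u\|^2-1|\le C\kappa$, we get
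\begin{equation}\label{eq:real}
\Re\langle G\wt\Phi,(\cH\Phi)\otimes\Omega\rangle\ge\E_\Phi[GE_\eps]-Cg\kappa .
\end{equation}
The choice $G=1$ shows that $\cH\ge-1$ and that $\E_\Phi\|u\|_4^4\le C$.

From now on, $\Theta$ denotes a smooth nonincreasing function, equal to one on $(-\infty,1/4]$ and to zero on $[1/2,\infty)$. Let $G=1-\Theta(g(E_\eps-\lambda))$. Its derivatives are supported where $E_\eps\le g$. There $\|u\|\le C$, so $G$ is admissible.

The quadratic form $\Phi\mapsto\langle\wt\Phi,G\wt\Phi\rangle$ defines a nonnegative operator on the finite-dimensional space $\Ran\Pi_\lambda$. Let $y$ be its largest eigenvalue and $\Phi$ a normalized eigenvector. Since $\cH\Phi\in\Ran\Pi_\lambda$, the left side of \eqref{eq:real} equals $y\langle\Phi,\cH\Phi\rangle\le y\lambda$. The right side is at least $y(\lambda+1/(4g))-Cg\kappa$. Hence $y\le Cg^2\kappa$, which proves \eqref{eq:tail}.
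\end{proof}

\section{Estimates for the vortex observables}\label{sec:vortex}

We use two published results on the Ginzburg--Landau energy. Part (a) is the Jacobian compactness theorem of Jerrard and Soner \cite{JSo}. Part (b) is the sharp lower bound for the energy of a vortex core; see \cite{JS1,AP}. Both are local statements, so they apply on $\T$. Note that $\omega(v)$ is twice the Jacobian of $v$.

\begin{proposition}\label{prop:GL}
Let $\eps\to0$ along a sequence, and let $E_\eps(v_\eps)\le C|\ln\eps|$.
\begin{itemize}
\item[(a)] Along a subsequence, $\omega(v_\eps)$ converges in the norm of $C^{0,1}(\T)^*$ to a finite sum $2\pi\sum_in_i\delta_{b_i}$ with $n_i\in\Z$, and $\pi\sum_i|n_i|\le\liminf E_\eps(v_\eps)/|\ln\eps|$.
\item[(b)] If the restriction of this limit to a disc $B_{2s}(b)$ is $\pm2\pi\delta_b$, then along the same subsequence $\liminf\big[E_\eps(v_\eps;B_s(b))-\pi\ln(s/\eps)\big]\ge c_*$.
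\end{itemize}
\end{proposition}

The following proof adapts the energy and stress tensor arguments of \cite{CJ,LX} to a single time.

\begin{proof}[Proof of Lemma \ref{lem:vortex}]
We pass to subsequences without further comment. Let $e\in[-\infty,0]$ be the limit of $E_\eps(v_N)-E_N$. Note that $|v_N|^2\to1$ in $L^2$.

\medskip\noindent{\it Step 1.} By Proposition \ref{prop:GL}(a), $\omega(v_N)$ converges to $2\pi\sum_in_i\delta_{b_i}$ with $\sum_i|n_i|\le n$. The bounds $|\nu_k|\le1/2$ force each of the $n$ disjoint discs $B_{2\rho}(z_k)$ to contain one of these points. So each disc contains exactly one point $b_k$. Its degree is $d_k$, and $\vartheta(b_k-z_k)\ge1/2$.

Since $\eta_k\to\vartheta(b_k-z_k)(b_k-z_k)$, we obtain $|b-z|\le r/2$. It follows that $\vartheta(b_k-z_k)=1$, so $\nu\to0$ and $\eta\to b-z$.

\medskip\noindent{\it Step 2.} Let $\T_s=\T\setminus\bigcup_kB_s(b_k)$. Proposition \ref{prop:GL}(b) and $W(z)=W(z^0)$ give, for small $s$,
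\begin{equation}\label{eq:out}
\limsup E_\eps(v_N;\T_s)\le e+W(z)+n\pi\ln(1/s).
\end{equation}
In particular $e$ is finite. Away from $b$, the sequence $v_N$ converges weakly in $H^1_{\rm loc}$ to a function $v$ of modulus one. Since $v_N$ is bounded in $L^4$, it also converges in $L^2(\T)$.

Testing $\omega(v_N)$ with functions that are constant near each $b_k$ shows that $v\bar u_b$ has degree zero around each $b_k$. Hence $v=e^{i(\theta+h\cdot x)}u_b$, with $h\in2\pi\Z^2$ and with $\theta$ periodic and in $H^1_{\rm loc}$ away from $b$. An integration by parts gives
\[
\int Z_\alpha\cdot j_b=\Big(q_b+2\pi\sum_kd_k(b_k-z_k)^\perp\Big)_\alpha=(q_z)_\alpha .
\]
Since $Z_\alpha$ is divergence free and vanishes near $b$, we find $\mu\to h$. The bound $|\mu|\le1/2$ forces $h=0$. This proves (i), except for the claim $\theta\in H^1(\T)$.

\medskip\noindent{\it Step 3.} Let $R_N=\nabla v_N-ij_bv_N$. Away from $b$, the sequence $R_N$ converges weakly to $iv\nabla\theta$, and $j(v_N)$ converges weakly to $j_b+\nabla\theta$. We have
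\[
|R_N|^2=|\nabla v_N|^2-2j_b\cdot j(v_N)+|j_b|^2|v_N|^2.
\]
Together with \eqref{eq:out} and \eqref{eq:W}, this implies
\[
\limsup\frac12\int_{\T_s}|R_N|^2\le e+W(z)-W(b)-\int_{\T_s}j_b\cdot\nabla\theta+o_s(1),
\]
where $o_s(1)\to0$ as $s\to0$.

The field $j_b$ is divergence free. On $\partial B_s(b_k)$ its normal component is bounded and has mean zero. So the last integral is at most $Cs\sum_k\int_{\partial B_s(b_k)}|\nabla\theta|$ in absolute value. By \eqref{eq:out}, $\int_{\T_s}|\nabla\theta|^2\le C\ln(1/s)$. Hence there are radii $s\to0$ with $\sum_k\int_{\partial B_s(b_k)}|\nabla\theta|^2\le Cs^{-1}\ln(1/s)$, and along them the integral tends to zero.

We conclude that, for every compact set $A$ avoiding $b$,
\begin{equation}\label{eq:excess}
\frac12\int_A|\nabla\theta|^2\le\limsup\frac12\int_A|R_N|^2\le e+W(z)-W(b)\le C|b-z| .
\end{equation}
Points have zero capacity, so $\theta\in H^1(\T)$. This completes (i) and proves (ii).

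\medskip\noindent{\it Step 4.} Fix $k$ and $\alpha$, and write $X=X_{k\alpha}$, $\zeta=\zeta_{k\alpha}$ and $Y_b=(\nabla X+\nabla X^T)j_b$. We examine the three terms in \eqref{eq:etadot}.

By Step 1, the first term tends to $-\dot z_{k,\alpha}=-2K_{k,\alpha}(z)$. Since $\nabla\zeta$ vanishes near $b$ and $j_b$ is divergence free, the third term tends to $2\int\nabla\zeta\cdot\nabla\theta$. In the second term we insert $\nabla v_N=ij_bv_N+R_N$. By \eqref{eq:excess}, its limit points are
\[
2\int\nabla X:j_b\otimes j_b+2\int Y_b\cdot\nabla\theta+O(|b-z|).
\]

To compute the first integral, put $S=j_b\otimes j_b-\frac12|j_b|^2\mathrm{Id}$. This tensor is divergence free away from $b$. Near $b_k$ we have
\[
j_b=d_k\frac{(x-b_k)^\perp}{|x-b_k|^2}+K_k(b)+O(|x-b_k|).
\]
Hence the flux of $S$ out of a small disc around $b_k$ is $2\pi d_kK_k(b)^\perp$. The field $X$ equals $-d_ke_\alpha^\perp/(2\pi)$ near $b_k$ and vanishes near the other vortices. The divergence theorem gives
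\[
\int\nabla X:j_b\otimes j_b=\int\nabla X:S=K_{k,\alpha}(b).
\]
Therefore
\[
\limsup|\dot\eta_{k\alpha}|\le C|b-z|+2\Big|\int(Y_b+\nabla\zeta)\cdot\nabla\theta\Big|.
\]
By \eqref{eq:zeta}, $\int(Y_z+\nabla\zeta^0_{k\alpha})\cdot\nabla\theta=0$. So the last term is at most
\[
C(|b-z|+r)\|\nabla\theta\|\le C(|b-z|+r^2),
\]
where we used \eqref{eq:excess}. None of the constants depends on $r$, and (iii) follows.
\end{proof}

\section{Proof of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\Psi=\Psi_{N,0}$ and $\Psi_t=\Psi_{N,t}$. By \eqref{eq:ass}, $\langle\Psi,H_N\Psi\rangle\le Ng$. So Lemma \ref{lem:comp} applies to $\Psi$, and Lemma \ref{lem:mom} applies to every $\Psi_t$. We put $\dist(u,\ph)=\min_{\beta\in\R}\|u-e^{i\beta}\ph\|$.

\medskip\noindent{\it Step 1: The initial field.} For normalized $\ph$,
\[
\dist(u,\ph)^2\le\big|\|u\|^2-1\big|+2\big(\|u\|^2-|\langle\ph,u\rangle|^2\big).
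\]
Lemma \ref{lem:mom} and \eqref{eq:ass} give $\E_\Psi\dist(u,\ph_N)^2=o(L^{-2})$. By Markov's inequality there are $\beta_N\to0$ such that the event $\mathcal B_N=\{L\dist(u,\ph_N)^2\le\beta_N\}$ satisfies
\begin{equation}\label{eq:B}
\bP_\Psi(\mathcal B_N^c)=o(1/L).
\end{equation}

Suppose that $L\dist(v_N,\ph_N)^2\to0$ and $E_\eps(v_N)\le CL$. For smooth $X$,
\[
\Big|\int X\cdot\big(j(v_N)-j(\ph_N)\big)\Big|\le C_X\dist(v_N,\ph_N)\,L^{1/2}\to0.
\]
With \eqref{eq:wp} it follows that
\begin{equation}\label{eq:init}
\tau(0,v_N)\to0,\qquad\eta(0,v_N)\to0 .
\end{equation}
Lemma \ref{lem:vortex}(ii), with $b=z^0$, now shows that
\begin{equation}\label{eq:lowB}
\inf_{u\in\mathcal B_N}E_\eps(u)\ge E_N-o(1).
\end{equation}

\medskip\noindent{\it Step 2: Concentration of the energy.} Let $\mathfrak m$ be the spectral measure of $\cH$ in the state $\Psi$. Choose $\xi_0$ with $\xi_0-\frac14\in C_c^\infty(\R)$ and $\min(s,\frac14)\le\xi_0(s)\le s$ for $s\ge-\frac14$. Put $\xi(\lambda)=g\,\xi_0(\lambda/g)$. By Fourier inversion and Lemma \ref{lem:comp}, the vectors $\xi(\cH)\Psi$ and $\xi(H_N/(2N)-g/4)\Psi$ differ by a negligible amount. Hence \eqref{eq:ass} implies
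\begin{equation}\label{eq:mean}
\int\min(\lambda,g/4)\,d\mathfrak m(\lambda)\le E_N+o(1).
\end{equation}

Fix $\delta>0$, and let $\Pi$ project onto $\Ran\Pi_{E_N-\delta}\otimes\Omega$. By \eqref{eq:lowB} and \eqref{eq:tail}, $\|\one_{\mathcal B_N}\Pi\|^2\le Cg^{-47}$ for large $N$. With \eqref{eq:B} we obtain
\[
\mathfrak m\big((-\infty,E_N-\delta]\big)\le\big(\|\Pi\one_{\mathcal B_N}\wt\Psi\|+\|\one_{\mathcal B_N^c}\wt\Psi\|\big)^2=o(1/L).
\]
Since $\cH\ge-1$, $E_N\le CL$ and $\delta$ is arbitrary, $\int(E_N-\lambda)_+\,d\mathfrak m\to0$. Combined with \eqref{eq:mean}, this gives $\int(\min(\lambda,g/4)-E_N)_+\,d\mathfrak m\to0$. So there are positive $\delta_N\to0$ with
\begin{equation}\label{eq:spec}
\mathfrak m\big((E_N+s,\infty)\big)\le\delta_N^2/s\qquad\text{for }0<s\le g/5 .
\end{equation}

Let $\Phi$ be the normalization of $\Pi_{E_N+\delta_N}\Psi$, and let $\Phi_t=e^{-it\wt H_N}\Phi$. By \eqref{eq:spec} and Lemma \ref{lem:comp},
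\begin{equation}\label{eq:close}
\sup_{t\in[0,T]}\|\Psi_t-\Phi_t\|\to0.
\end{equation}
By \eqref{eq:tail}, the event $\mathcal A_N=\{E_\eps(u)<E_N+\delta_N+1/g\}$ satisfies
\begin{equation}\label{eq:A}
\bP_{\Phi_t}(\mathcal A_N^c)\le Cg^{-47}\qquad\text{for all }t.
\end{equation}

\medskip\noindent{\it Step 3: The moving cutoff.} Let $P_0$ project onto the momenta $|p|\le\Lambda_0$, and put $v=P_0u$. On $\mathcal A_N$ we have $\|u\|_{H^1}^2\le CL$. The embeddings $H^{2/3}\subset L^6$ and $W^{1,6/5}\subset H^{1/3}$ give
\[
\|u-v\|_6\le C\Lambda_0^{-1/3}L^{1/2},\qquad
\|P_0(|u|^2u)-|v|^2v\|\le C\Lambda_0^{-1/3}L^{3/2}.
\]
Since $g\Lambda_0^{-1/3}L^2\to0$, it follows that
\begin{equation}\label{eq:proj}
E_\eps(v)\le E_N+o(1),\qquad (\partial_t+\cL)\big[\eta(t,P_0u)\big]=\dot\eta(t,v)+o(1),
\end{equation}
uniformly for $u\in\mathcal A_N$ and $t\in[0,T]$.

Put $R(t)=r^2e^{9C_0t}$, and fix $r$ so small that $R(T)\le r/2$. Define
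\[
G_t(u)=\Theta\big(\|v\|^2/8\big)\,\Theta\big(|\tau(t,v)|\big)\,\Theta\big(|\eta(t,v)|/R(t)\big).
\]
In this step constants other than $C_0$ may depend on $r$. The function $G_t$ is admissible, with
\[
|\partial_tG_t|+\|G_t'\|\le C\Lambda_0,\qquad \|G_t'\|_{L^\infty}\le C\Lambda_0^2.
\]
We claim that, for large $N$,
\begin{equation}\label{eq:barrier}
(\partial_t+\cL)G_t\ge0\quad\text{on }\mathcal A_N,\qquad t\in[0,T].
\end{equation}

It suffices to consider $u\in\mathcal A_N$ with $|\tau|\le1/2$ and $|\eta|\le R(t)/2\le r/4$. By \eqref{eq:proj}, Lemma \ref{lem:vortex} applies to every sequence of such fields and times. Arguing by contradiction, we find that for large $N$ all of them satisfy
\[
\|v\|^2<2,\qquad|\tau|<\tfrac14,\qquad|(\partial_t+\cL)\eta|\le C_0(|\eta|+2r^2).
\]
Thus the first two factors of $G_t$ equal one near $(t,u)$. The third factor varies only where $|\eta|\ge R(t)/4\ge r^2/4$. There $|(\partial_t+\cL)\eta|\le9C_0|\eta|$, and so $(\partial_t+\cL)(|\eta|/R)\le0$. Since $\Theta$ is nonincreasing, \eqref{eq:barrier} follows.

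On $\mathcal A_N^c$ we use the bound $|(\partial_t+\cL)G_t|\le C\Lambda_0^3+Cg\Lambda_0^2\|u\|_4^3$. Then Lemma \ref{lem:liou}, \eqref{eq:A} and H\"older's inequality give
\[
\frac d{dt}\E_{\Phi_t}G_t\ge-C\big(g^{-40}+g^{12-47}+g^{9-47/4}\big)=-o(1).
\]
At time zero, \eqref{eq:init} shows that $G_0=1$ on $\mathcal A_N\cap\mathcal B_N$ for large $N$. By \eqref{eq:TV}, \eqref{eq:B}, \eqref{eq:close} and \eqref{eq:A}, this event has $\bP_\Phi$-probability tending to one. Hence $\inf_t\E_{\Phi_t}G_t\to1$. Using \eqref{eq:TV} and \eqref{eq:close} once more, we conclude that
\begin{equation}\label{eq:good}
\inf_{t\in[0,T]}\bP_{\Psi_t}\big(\mathcal A_N\cap\{G_t>0\}\big)\to1 .
\end{equation}

\medskip\noindent{\it Step 4: Conclusion.} For sequences in the event \eqref{eq:good}, Lemma \ref{lem:vortex} yields $|b-z|\le Cr^2$ and $\|\nabla\theta\|\le Cr$, with $C$ independent of $r$. The map $b\mapsto u_b$ is continuous into $L^2$ modulo constant phases. Also $\int\chi\,(\omega(u)-\omega(v))\to0$ uniformly on $\mathcal A_N$. Since $r$ is arbitrary,
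\begin{equation}\label{eq:prob}
\dist(u,u_{z(t)})+\Big|\int\chi\,\omega(u)-2\pi\sum_kd_k\chi(z_k(t))\Big|\to0
\end{equation}
in $\bP_{\Psi_t}$-probability, uniformly in $t\in[0,T]$. By Lemma \ref{lem:mom}, $\|u\|^2$ is uniformly integrable and $\gamma_{N,t}$ is close to $\E_{\Psi_t}|u\rangle\langle u|$. This proves \eqref{eq:res1}.

By the last bound in Lemma \ref{lem:mom}, \eqref{eq:res2} follows if we can take the expectation of the second term in \eqref{eq:prob}. On the event $\{E_\eps(u)\le E_N+2L\}$, the integral $\int\chi\,\omega(u)$ is uniformly bounded by Proposition \ref{prop:GL}(a). On the complement we use $|\int\chi\,\omega(u)|\le C\|u\|\|\nabla u\|$.

From \eqref{eq:spec}, \eqref{eq:tail}, \eqref{eq:TV} and Lemma \ref{lem:comp},
\[
\bP_{\Psi_t}\big(E_\eps(u)>E_N+2s\big)\le C\big(\delta_N^2/s+g^{-47}\big)\qquad\text{for }L\le s\le g/5.
\]
On the event $\{E_N+2s<E_\eps\le E_N+4s\}$ we have $\|u\|\|\nabla u\|\le Cs^{1/2}$. These events, for $s=L,2L,4L,\dots$ up to $g/5$, therefore contribute $o(1)$ in total. The remaining event $A$ has probability $o(1/g)$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:mom}, it contributes at most
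\[
Cg^{1/2}\big(\bP_{\Psi_t}(A)+\kappa\big)^{1/2}=o(1).
\]
This proves \eqref{eq:res2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:data}]
Let $s=\eps^{1/2}$, and let $U$ be a minimizer for $I(s/\eps)$. We may assume $|U|\le1$. On $B_s(z^0_k)$ we can write
\[
u_{z^0}=e^{i\theta_k}\Big(\frac{x-z_k^0}{|x-z_k^0|}\Big)^{d_k},
\]
where $\R^2$ is identified with $\mathbb C$ and $\nabla\theta_k$ is bounded. On this disc put $\ph=e^{i\theta_k}U((x-z_k^0)/\eps)$, with $U$ conjugated if $d_k=-1$. Outside the discs put $\ph=u_{z^0}$. By \eqref{eq:W} and the definition of $c_*$, we have $E_\eps(\ph)=E_N+o(1)$. Moreover $j(\ph)\to j_{z^0}$ in $L^1$.

Let $M=\|\ph\|^2=1+O(\eps)$. Since $\int(|\ph|^2-M)^2\le\int(|\ph|^2-1)^2$, normalization multiplies the energy by at most $1+O(\eps)$. Hence $\ph_N=M^{-1/2}\ph$ is well prepared, and $\|\ph_N\|_\infty\le2$.

Next let $F_0=\min\{1,f_V(\cdot/\fa)/\ln(\ell/\fa)\}$. This function equals one outside $B_\ell$ and satisfies $\|\nabla F_0\|_1\le C\ell$. The scattering equation gives
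\[
\int2|\nabla F_0|^2+V_\fa F_0^2=\frac{4\pi}{\ln(\ell/\fa)}=\frac gN\Big(1+O\Big(\frac{g\ln N}N\Big)\Big).
\]
Put $\Xi=\ph_N^{\otimes N}\prod_{i<k}F_0(x_i-x_k)$. Then $\|\Xi-\ph_N^{\otimes N}\|^2\le CN^2\ell^2$. So $\Psi_{N,0}=\Xi/\|\Xi\|$ satisfies the first condition in \eqref{eq:ass}.

In the energy of $\Xi$ we bound the undifferentiated factors $F_0$ by one, except for the factor multiplying the potential of the same pair. Every mixed term contains a factor $\|\nabla F_0\|_1$, and their sum is negligible. Young's inequality for the pair terms then gives
\[
\frac1N\langle\Psi_{N,0},H_N\Psi_{N,0}\rangle\le\|\nabla\ph_N\|^2+\frac g2\|\ph_N\|_4^4+o(1)=\frac g2+2E_\eps(\ph_N)+o(1).
\]
This is the second condition in \eqref{eq:ass}.
\end{proof}

\end{document}
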